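# The Agmon distance for magnetic wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the logarithmic asymptotics of the splitting between two purely magnetic wells in the plane, with the exact constant, in every Hölder class $C^k$ with $k>2$ and every Gevrey class $G^s$ with $s>1$. The splitting is governed by the conformal metric $B^{1/2}|dx|$ at scale $\sqrt{\log(1/h)/h}$ in the first case, and by $B^{s/(2s-1)}|dx|$ at scale $h^{-s/(2s-1)}$ in the second. The upper bound holds for every symmetric double well. The matching lower bound holds for almost every mirror-symmetric one, for all $h$ outside a set of density zero. This also determines the generic order of tunneling for $C^\infty$ fields.

## 1. Introduction

Let $L=(-ih\nabla-A)^2$ on $L^2(\mathbb R^2)$, with field $B=\operatorname{curl}A$, eigenvalues $\lambda_1\le\lambda_2\le\cdots$ and orthonormal eigenfunctions $\psi_j$. We call $B$ a *double well* if:

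- $b_0=\inf B$ is positive, and $\liminf_{|x|\to\infty}B>b_0$;
- $b_0$ is attained at exactly two points $z_\pm$, which are nondegenerate minima;
- $B$ is invariant under a line or point reflection exchanging $z_\pm$.

It is a *mirror double well* if this reflection is $\iota(x_1,x_2)=(-x_1,x_2)$.

For electric wells, $-h\log(\lambda_2-\lambda_1)$ tends to the Agmon distance between the wells (Simon [17], Helffer–Sjöstrand [11]). The problem for magnetic wells was raised by Helffer and Mohamed [10, Remark 3.4], who expected the order $e^{-C/\sqrt h}$.

### Previous results

- For general smooth fields, Agmon's method gives decay $e^{-c/\sqrt h}$. For analytic fields, Guedes Bonthonneau, Raymond and Vũ Ngọc [8] proved decay $e^{-c/h}$, with $c$ unspecified.
- Fournais, Morin and Raymond [7] computed the splitting for radial wells.
- Fournais, Guedes Bonthonneau, Morin and Raymond [6] proved $\lambda_2-\lambda_1\sim c\,h^{3/2}e^{-S_0/h}$. They assume two reflection symmetries, analyticity in one variable, small variations, a monotonicity condition, and a complex level curve joining the wells.
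- For electric wells in a constant field, Fefferman, Shapiro and Weinstein [4,5] showed that the splitting can vanish (see also [1]). They also proved a lower bound $\exp(-h^{-1-\varepsilon})$ outside a set of density zero, for weak fields and distant wells.

To my knowledge, no lower bound was known for positive magnetic wells outside such special classes.

### New results

Fix one of the following classes $\mathcal C$, together with its weight $\omega$ and index $\sigma$.

**(H)** For $k>2$, let $\mathcal C=\bigcap_{k'<k}C_b^{k'}(\mathbb R^2)$, $\omega(K)=k\log(1+K)$ and $\sigma=0$.

**(G)** For $s>1$ and $\tau>0$, let $\mathcal C$ consist of the $B$ with $\sup_n\|\nabla^nB\|_\infty/(\tau'^n n!^s)<\infty$ for every $\tau'>\tau$. Here $\nabla^nB$ carries the norm of a multilinear form. Let $\omega(K)=s(K/\tau)^{1/s}$ and $\sigma=1/s$.

Define $\Lambda=\Lambda(h)>0$ and $\kappa$ by
$$h\Lambda^2=\omega(\Lambda),\qquad \kappa(b)=\min_{t>0}\Big(b\,t^{\sigma-1}+\frac t4\Big).\tag{1}$$
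Explicitly:

| Class | $\Lambda$ | $\kappa(b)$ |
|---|---|---|
| (H) | $(1+o(1))\sqrt{k\log(1/h)/(2h)}$ | $\sqrt b$ |
| (G) | $(s^s/\tau)^{\frac1{2s-1}}\,h^{-\frac s{2s-1}}$ | $(2-\sigma)(4-4\sigma)^{-\frac{s-1}{2s-1}}\,b^{\frac s{2s-1}}$ |

Let $d_B$ be the distance of the metric $\kappa(B(x))|dx|$, and put $S(B)=d_B(z_+,z_-)$.

**Theorem A.** *Let $B\in\mathcal C$ be a double well and let $\varepsilon>0$. For small $h$,*
$$|\psi_j(x)|\le \exp\big(\varepsilon\Lambda-(1-\varepsilon)\Lambda\, d_B(x,\{z_\pm\})\big)\qquad(j=1,2,\ x\in\mathbb R^2),$$
*and $\lambda_2-\lambda_1\le e^{-(S(B)-\varepsilon)\Lambda}$.*

Let $Z$ be the centered real stationary Gaussian field with spectral density $\langle\xi\rangle^{-2}e^{-2\omega(|\xi|)}$, and put $W=e^{-|x|^2}(Z+Z\circ\iota)$. Almost surely $W\in\mathcal C$. This follows from Kolmogorov's criterion in case (H), and from the moments of $\nabla^nZ$ and Sobolev embedding in case (G).

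**Theorem B.** *Let $B_0\in\mathcal C$ be any mirror double well, let $\eta>0$, and put $B=B_0+\eta W$. Almost surely on the event that $B$ is a double well, there is a set $\mathcal E\subset(0,1)$ with $\int_{\mathcal E}dh/h<\infty$ such that*
$$\lambda_2-\lambda_1=\exp\big(-(S(B)+o(1))\Lambda\big)\qquad\text{as }h\to0,\ h\notin\mathcal E .$$

The probability of this event tends to $1$ as $\eta\to0$.

**Corollary C.** *(i) For every double well $B\in C_b^\infty$ and every $N$, one has $\lambda_2-\lambda_1\le e^{-N\sqrt{\log(1/h)/h}}$ for small $h$.*

*(ii) Let $N(h)\to\infty$ as $h\to0$, and let $B_0\in C_b^\infty$ be a mirror double well. Among the mirror-symmetric Schwartz functions $V$ for which $B_0+V$ is a double well, a residual set satisfies $\lambda_2-\lambda_1>e^{-N(h)\sqrt{\log(1/h)/h}}$ along a sequence $h\to0$.*

Thus $e^{-C/\sqrt h}$ is never the true order for a smooth field, but the exponent $1/2$ of Helffer and Mohamed is generically correct. The law $e^{-S_0/h}$ of [6] is destroyed by arbitrarily small smooth perturbations. The fields of [6] also show that "almost surely" cannot be dropped from Theorem B. We do not obtain a prefactor, and our lower bound uses the mirror symmetry.

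### Mechanism and credit

In a field $b$, a hop of length $d$ costs $e^{-bd^2/4h}$. Starting another hop requires a Fourier component of the field at frequency $bd/h$, which has size $e^{-\omega(bd/h)}$. Formula (1) minimizes the cost per unit length.

This is a version of the sub-barrier scattering of Shklovskii and Efros [16]. The role of analyticity in magnetic decay was found by Erdős [3]. The same scales appear, without sharp constants, in work on Bergman kernels by Christ [2] and Hezari–Xu [12]. Our upper bound combines the Darboux coordinates of [6,8] with momentum weights in the spirit of Nakamura [14].

For the lower bound, we look at the maximum of the eigenfunction density against a weight slightly steeper than $d_B$. If the splitting is too small, almost every small modification of the field near that point either moves the maximum or opens the gap.

## 2. Scales and the gap above the doublet

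Put
$$\ell=h\Lambda,\qquad \hbar=h/\ell^2=1/\omega(\Lambda).$$
Then $\ell,\hbar\to0$, $\ell\Lambda=1/\hbar$ and $\log(1/h)\le C/\hbar$. In the coordinate $X=(x-x_0)/\ell$,
$$L-hE=\ell^2\mathcal P,\qquad \mathcal P=\Pi^2-\hbar E,\qquad \Pi=-i\hbar\nabla-\mathcal A,\qquad\operatorname{curl}\mathcal A=B .$$
With $D=\Pi_1+i\Pi_2$ we have
$$\Pi^2=D^*D+\hbar B=DD^*-\hbar B.\tag{2}$$

By *interior estimates* we mean the standard elliptic estimates on discs of radius $\hbar$. They bound local $W^{2,4}$ and $C^{1,1/2}$ norms of $u$ by $\hbar^{-C}$ times the local $L^2$ norm of $u$ plus the local supremum of $\mathcal Pu$. Inner products are antilinear in the first slot.

Throughout, $\mathcal K$ is a family of double wells that is bounded in $\mathcal C$ and compact in $C_b^2$. All estimates are uniform on $\mathcal K$.

**Lemma 1.** *We have $b_0h\le\lambda_1\le\lambda_2\le b_0h+Ch^2$, $\lambda_2-\lambda_1=o(h^2)$ and $\lambda_3-\lambda_2\ge ch^2$.*

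*Proof.* For a smooth single well, $\lambda_j=b_0h+\mu_jh^2+o(h^2)$ with $\mu_1<\mu_2<\cdots$ [9,15]. We reduce to this case.

Take a sequence $h\to0$ with $B_h\to B_\infty$ in $C_b^2$. Multiplying $B_h$ and $h$ by the same factor $1+o(1)$, we may keep $b_0$ fixed. By (2), the form of $L-b_0h$ is
$$Q(u)=\|\ell Du\|^2+h\int(B-b_0)|u|^2 .$$
Localize to discs of radius $r=Th^{1/4}$ about the wells, with $T\to\infty$ slowly. The IMS error is at most $CT^{-4}Q$. On the exterior, $Q\ge chr^2\|u\|^2$, and $hr^2\gg h^2$.

On each disc, compare $B_h$ with a translate $B^0$ of a fixed smooth single well having the 2-jet of $B_\infty$. Solve $\Delta w=B_h-B^0$ there with $|w|\le o(1)r^4$. This is $o(h)$ if $T$ grows slowly enough. In suitable gauges $D_{B_h}=e^{-w/h}D_{B^0}e^{w/h}$, so $Q_{B_h}(u)=(1+o(1))Q_{B^0}(e^{w/h}u)$. The min–max principle concludes. ∎

## 3. The upper bound

Given $x_0$ and a small $r>0$, put $b=B(x_0)$ and define the local model
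$$\tilde B=b+\chi\big((x-x_0)/r\big)(B-b).$$
Here $\chi$ is a fixed cutoff equal to $1$ on the unit disc; in case (G) it is Gevrey of order less than $s$. Let $\tilde L$ be the corresponding operator, gauged to agree with $L$ on $|x-x_0|\le r$.

**Proposition 2.** *Let $\gamma,\varepsilon>0$. If $r\le r_0(\gamma,\varepsilon)$ and $h$ is small enough, depending also on $r$, then*
$$\big\|e^{p\Lambda e\cdot x}(\tilde L-hE)^{-1}e^{-p\Lambda e\cdot x}\big\|\le h^{-1}e^{(p^2/b+\varepsilon)/\hbar}$$
*for all unit vectors $e$, all $0\le E\le b-\gamma$ and all $0\le p\le\kappa(b)-\varepsilon$.*

*Proof. Coordinates.* Take $x_0=0$ and $e=(1,0)$. Put
$$y_1=x_1,\qquad y_2=Y(x)=b^{-1}\int_0^{x_2}\tilde B(x_1,t)\,dt,$$
and use the gauge $(-bY,0)$. The functions $\alpha=\partial_1Y$ and $\beta=\partial_2Y$ satisfy $|\alpha|+|\beta-1|\le Cr$. With $P_1=-ih\partial_{y_1}+by_2$ and $P_2=-ih\partial_{y_2}$, the form of $\tilde L-hE$ is
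$$\int\big(|(P_1+\alpha P_2)u|^2+\beta^2|P_2u|^2-hE|u|^2\big)\beta^{-1}dy.\tag{3}$$

*The weight.* Let $\xi$ be the Fourier variable dual to $y_2$. For $\theta<1$ and $T>0$ set
$$N(\xi)=\min\big(p\ell,\ \theta(h|\xi|-T\sqrt h)_+\big),\qquad F'=(p\ell-N)/b .$$
We regard $N$ and $F$ as Fourier multipliers. Conjugation by $e^{p\Lambda y_1+F}$ fixes $P_2$ and sends $P_1$ to $P_1+iN$.

Put $p'=p+T\sqrt\hbar$. Choose $\theta$ so close to $1$ that, for small $h$, both $p'\le\theta\kappa(b)$ and
$$\operatorname{osc}F\le p'^2/(\theta b\hbar)\le(p^2/b+\varepsilon/2)/\hbar .\tag{4}$$
The modulus of continuity $g$ of $F$ satisfies $g(\zeta)\le C\ell\zeta$. By (1), it also satisfies
$$g(t\Lambda)\le\frac1{b\hbar}\int_{-t/2}^{t/2}(p'-\theta|t'|)_+dt'=\frac1{b\hbar}\max_{0\le t'\le t}\Big(p't'-\frac{\theta t'^2}4\Big)\le\frac{\theta t^\sigma}\hbar .\tag{5}$$

*The coefficients.* We claim that $\|e^Ffe^{-F}-f\|\to0$ for $f=\alpha$ and $f=\beta$. Fix $y_1$ and view $f$ as a function of $y_2$. Its derivative has compact support, and Fourier inversion gives
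$$\|e^Ffe^{-F}-f\|\le\int|\widehat{f'}(\zeta)|\,\frac{e^{g(|\zeta|)}-1}{|\zeta|}\,d\zeta.\tag{6}$$

In case (H), $f\in C^{k'}$ for all $k'<k$, since $\partial_2\alpha=\partial_1\tilde B/b$. Split $f$ smoothly at frequency $1/\ell$. By (6), the low part contributes $O(\ell)$. The high part is $O(\ell^{k'})$, and conjugation costs at most $C\Lambda^{\theta k}$ by (5). Since $\ell=\Lambda^{-1+o(1)}$, the claim follows.

In case (G), the change of variable increases the type $\tau$ by a factor of at most $1+Cr$. To see this, note that an $n$-th derivative of $f\circ Y^{-1}$ depends only on the Taylor polynomials of degree $n$ of $f$ and $Y$ in $x_2$. Consider the complex disc of radius
$$r_n=(1-r)^2\tau^{-1}n!^{-(s-1)/n}.$$
On it, the $j$-th Taylor terms of $f$ and $\partial_2Y$ are at most $C(1-r)^j$, and they tend to $0$ as $n\to\infty$ for fixed $j\ge1$. So the polynomial of $f$ is bounded, and that of $Y$ has derivative $1+O(r)+o(1)$. The latter has a holomorphic inverse on a disc of radius $(1-Cr)r_n$, and Cauchy's inequality gives the assertion.

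For small $r$ we therefore have $|\widehat{f'}(\zeta)|\le Ce^{-\theta'\omega(|\zeta|)}$ with some $\theta'>\theta$. By (5), $g\le\theta\omega$. Dominated convergence in (6) proves the claim. The same statement follows for $\beta^{-1}$ and for products.

*Coercivity.* Let $q(u)=\|P_1u\|^2+\|P_2u\|^2$, so that $q(u)\ge bh\|u\|^2$. The real part of the conjugated form (3) is at least
$$q(u)-\|Nu\|^2-hE\|u\|^2-(Cr+o(1))\,q(u).$$
We have $q(u)-\|Nu\|^2\ge(1-\theta^2)q(u)$. After a Fourier transform and scaling, the same form is also at least $h\|u\|^2$ times the ground energy of
$$-b^2\partial_\xi^2+\xi^2-\theta^2(|\xi|-T)_+^2 .$$
This energy increases to $b$ as $T\to\infty$. Choose $T$ large and then $r$ small. The real part is then at least $ch\|u\|^2$.

Together with (4), this gives the claimed bound as an a priori estimate for $e^{p\Lambda x_1}(\tilde L-hE)e^{-p\Lambda x_1}$. These operators form an analytic family with fixed domain, invertible at $p=0$ by (2). The continuity method and the Combes–Thomas argument finish the proof. ∎

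**Proof of Theorem A.** Let $\delta>0$ and suppose $B(x_0)\ge b_0+2\gamma$. Take a cutoff $\chi_1$ supported in $|x-x_0|<r$ and equal to $1$ on $|x-x_0|\le(1-\delta)r$. Then
$$\chi_1\psi_j=(\tilde L-\lambda_j)^{-1}[L,\chi_1]\psi_j .$$
Split the annulus into small pieces, and apply Proposition 2 in the direction from each piece to $x_0$. Since $1/\hbar=o(\Lambda)$, interior estimates give
$$|\psi_j(x_0)|\le e^{-(\kappa(B(x_0))-C\delta)\Lambda r}\sup_{|x-x_0|\le r}|\psi_j| .$$

Consider the bounded function $|\psi_j|\exp\big((1-\varepsilon)\Lambda\min(d_B(\cdot,\{z_\pm\}),T)\big)$. If $\delta$ and $r$ are small, its value at each such $x_0$ is at most half its supremum. So the supremum is reached in $\{B\le b_0+2\gamma\}$. There it is at most $e^{\varepsilon\Lambda}$ if $\gamma$ is small, since $|\psi_j|\le h^{-C}$. Letting $T\to\infty$ proves the decay estimate.

Now choose $\psi_1$ with symmetric modulus. Let $\chi_\pm$ be Lipschitz cutoffs equal to $1$ where $d_B(\cdot,z_\pm)\le S/2-2\varepsilon$ and to $0$ where $d_B(\cdot,z_\pm)\ge S/2-\varepsilon$. The functions $\chi_\pm\psi_1$ have disjoint supports and squared norms tending to $1/2$. Their energies are $\lambda_1\|\chi_\pm\psi_1\|^2+h^2\|\psi_1\nabla\chi_\pm\|^2$. Min–max gives $\lambda_2-\lambda_1\le e^{-(S-C\varepsilon)\Lambda}$. ∎

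## 4. Local analysis

Fix sequences $h\to0$, $B_h\to B_\infty$ in $\mathcal K$, and $x_h\to x_\infty$. We work in $X=(x-x_h)/\ell$, with $b=B_\infty(x_\infty)$ and $E=\lambda_j/h$, where $j=1$ or $2$. We use the radial gauge.

On bounded sets, $\mathcal A$ is within $O(e^{-c/\hbar})$ in $C^1$ of a polynomial potential $\mathcal A'$ that is uniformly bounded on a complex neighborhood. In case (H), take the linear part. In case (G), where $\ell\asymp\hbar^{s-1}$, take the Taylor polynomial of degree $\lfloor c/\hbar\rfloor$.

The *profile* of a sequence of functions $u$ is the upper semicontinuous function
$$u^*(X)=\limsup_{h\to0,\ X'\to X}\hbar\log|u(X')| .$$
All profiles below are locally bounded above. We pass to subsequences freely. When we use a lower bound on a profile at a point, we first pass to a subsequence that realizes it. A quantity is *negligible* if it is $O(e^{-Q/\hbar})$ for every $Q$.

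**Lemma 3.** *Suppose $(\mathcal Pu)^*\le f$ on an open set, where $f$ is a real constant. Along a subsequence, $v=\max(u^*,f)$ satisfies $\Delta v\ge-C_0$, in the sense that $v+C_0|X|^2/4$ is subharmonic. Moreover*
$$\max\big(\hbar\log(|u|+|\nabla u|),\,f\big)\to v$$
*locally in measure. The constant $C_0$ depends only on $\mathcal K$.*

*Proof.* On a given compact set choose $f_h\to f$ with $|\mathcal Pu|\le\hbar e^{f_h/\hbar}$. Put
$$U=\big(u,\ \hbar^{-1/2}\overline{Du},\ e^{f_h/\hbar}\big),$$
and give its components the connections with potentials $\mathcal A/\hbar$, $-\mathcal A/\hbar$ and $0$. By (2), $|\nabla_{\bar z}U|\le C\hbar^{-1/2}|U|$.

Let $\alpha=\langle U,\nabla_{\bar z}U\rangle/|U|^2$ and $\beta=\langle U,\nabla_zU\rangle/|U|^2$. Differentiation gives
$$\partial\bar\partial\log|U|^2=2\operatorname{Re}\partial\alpha+\Big(\frac{|\nabla_zU|^2}{|U|^2}-|\beta|^2\Big)-\Big(\frac{|\nabla_{\bar z}U|^2}{|U|^2}-|\alpha|^2\Big)+\frac{\langle U,[\nabla_{\bar z},\nabla_z]U\rangle}{|U|^2}.$$
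The right side is at least $2\operatorname{Re}\partial\alpha-C/\hbar$, and $|\alpha|\le C\hbar^{-1/2}$. Hence $\hbar\log|U|+C_0|X|^2/4$ is a subharmonic function plus a uniform $O(\sqrt\hbar)$.

By the compactness theorem for subharmonic functions [13, Theorem 4.1.9], a subsequence of $\hbar\log|U|$ converges in $L^1_{\rm loc}$ to $U^*$. Interior estimates give $U^*=\max(u^*,f)\ge(\nabla u)^*$, and both assertions follow. ∎

If $\mathcal Pu$ is locally negligible, we may let $f\to-\infty$. Then on a connected set either $u^*\equiv-\infty$ or $\Delta u^*\ge-C_0$.

**Lemma 4.** *A subharmonic function $v\not\equiv-\infty$ is touched from above by a quadratic polynomial at almost every point.*

*Proof.* Locally $v$ is a harmonic function plus $\int\log|z-\zeta|\,d\mu(\zeta)$. Take a typical point as the origin. The weak-type bounds for the maximal function and for maximal singular integrals [18] give a finite $K$ such that, for all $r$,
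$$\mu(|\zeta|\le r)\le Kr^2,\qquad \Big|\int_{|\zeta|>r}\zeta^{-2}d\mu\Big|\le K .$$
The function $\log|1-z/\zeta|+\operatorname{Re}(z/\zeta)$ is at most $2|z/\zeta|$. For $|\zeta|>2|z|$ it equals $-\frac12\operatorname{Re}(z^2/\zeta^2)+O(|z/\zeta|^3)$. Its integral against $\mu$ is therefore at most $CK|z|^2$. ∎

Adding a potential $a$ to $\mathcal A$ changes $\mathcal P$ by $-V_a+a^2$, where $V_a=a\cdot\Pi+\Pi\cdot a$. We have
$$\langle w,V_au\rangle=\int a\cdot J,\qquad J=\bar w\,\Pi u+\overline{\Pi w}\,u .$$
The next lemma says that some Gaussian wave packet of controlled frequency couples two given solutions without cancellation.

**Lemma 5.** *Suppose $(\mathcal Pu)^*<u^*$ and $(\mathcal Pw)^*<w^*$ at $X_0$. Let $\varphi_1,\varphi_2$ be real quadratic polynomials such that $u^*-\varphi_1$ and $w^*-\varphi_2$ have strict local maxima equal to $0$ at $X_0$. Let $\chi$ be a cutoff with small support, equal to $1$ near $X_0$. Along a subsequence, there are a coordinate vector $\mathbf e$ and $\xi\in\hbar\mathbb Z^2$ such that*
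$$|\xi|\le|\nabla\varphi_1(X_0)|+|\nabla\varphi_2(X_0)|+o(1),\qquad\Big|\int\chi^2e^{(i\xi\cdot X-\varphi_1-\varphi_2)/\hbar}\,\mathbf e\cdot J\Big|\ge e^{-o(1)/\hbar}.$$
*The same holds if the coefficients of the $\varphi_i$ are first changed by $o(1)$.*

*Proof.* Normalize so that $u^*(X_0)=w^*(X_0)=0$, and change gauge so that $\mathcal A'(X_0)=0$.

*Step 1: $J^*(X_0)\ge0$.* Fix $\delta>0$. On a small disc about $X_0$, the $C^{1,1/2}$ norms of $u$ and $w$ are at most $e^{\delta/\hbar}$. By Lemma 3, upper semicontinuity and the sub-mean inequality, both 1-jets exceed $e^{-\delta/\hbar}$ on most of the disc.

Apply Taylor's formula within distance $e^{-5\delta/\hbar}$ of such a point. This yields a disc of radius $e^{-C\delta/\hbar}$ on which $|u|,|w|\ge e^{-C\delta/\hbar}$. There
$$J/(\bar wu)=-i\hbar\nabla\log(u/\bar w)-2\mathcal A$$
has curl $-2B$, which is bounded away from zero. By Stokes' theorem, $|J|\ge e^{-C\delta/\hbar}$ somewhere on that disc. Let $\delta\to0$.

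*Step 2: frequency bound.* Fix $\delta>0$ and let $|\xi|\ge|\nabla\varphi_1(X_0)|+\delta$. Put $e_\xi=e^{-(\varphi_1+i\xi\cdot X)/\hbar}$. We claim that, uniformly in $\xi$,
$$\int\chi f e_\xi u=O(e^{-c/\hbar})\tag{7}$$
for every $f$ that is holomorphic and uniformly bounded near $\operatorname{supp}\chi$. The maximum is strict, so we may shrink the support of $\chi$.

Let $\mathcal P'$ be the operator with potential $\mathcal A'$. Its transpose satisfies
$$e_\xi^{-1}\,{}^t\mathcal P'e_\xi=q-\mathcal N,\qquad q=(\xi-i\nabla\varphi_1-\mathcal A')^2 .$$
Here $\mathcal N$ is $\hbar^2\Delta$ plus $\hbar$ times a first-order operator with holomorphic coefficients of size $O(\langle\xi\rangle)$. On a small complex neighborhood of $X_0$ we have $|q|\ge c\langle\xi\rangle^2$.

Cauchy's inequalities on nested polydiscs give $|(\mathcal Nq^{-1})^jf|\le C(Cj\hbar)^j$ for $j\hbar\le1$. Take $n=\lfloor c/\hbar\rfloor$ and $f_n=\sum_{j<n}q^{-1}(\mathcal Nq^{-1})^jf$. Then $f_n$ is bounded and $(q-\mathcal N)f_n=f+O(e^{-c/\hbar})$. Integrate by parts and write
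$$\mathcal P'(\chi u)=\chi\mathcal Pu+[\mathcal P,\chi]u+(\mathcal P'-\mathcal P)\chi u .$$
Each term is exponentially small against $e_\xi$. This proves (7).

*Step 3.* The functions $\chi e^{-\varphi_1/\hbar}u$ and $\chi e^{-\varphi_1/\hbar}\Pi u$ have $H^1$ norms at most $e^{o(1)/\hbar}$. By (7) and an integration by parts, their parts at semiclassical frequencies above $|\nabla\varphi_1(X_0)|+\delta$ are exponentially small in $L^2$. The same holds for $w$ and $\varphi_2$.

Hence the Fourier coefficients of $\chi^2e^{-(\varphi_1+\varphi_2)/\hbar}J$ on a square of side $2\pi$ are exponentially small for $|\xi|>|\nabla\varphi_1(X_0)|+|\nabla\varphi_2(X_0)|+2\delta$. This function has $W^{1,4}$ norm at most $e^{o(1)/\hbar}$. By Step 1, its supremum, and thus its $L^2$ norm, is at least $e^{-o(1)/\hbar}$. By Parseval's identity and the $H^1$ bound, so is its largest Fourier coefficient. ∎

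Now suppose $x_\infty$ is not a well of $B_\infty$. Take the local model of Section 3 at $x_h$, with $r\to0$ slowly enough that Proposition 2 holds with $\varepsilon\to0$. Let $G$ be the inverse of the corresponding $\mathcal P$. Write $\kappa=\kappa(b)$ and
$$H(t)=\max_{0\le p\le\kappa}\big(pt-p^2/b\big).$$
Thus $H(t)=bt^2/4$ for $0\le t\le2\kappa/b$.

Suppose $|f|\le e^{(C-|X|^2/C)/\hbar}$. Split $f$ over small squares and apply Proposition 2 and interior estimates. This gives $|Gf|+|\Pi Gf|\le e^{(C'-\kappa|X|/2)/\hbar}$ and
$$(|Gf|+|\Pi Gf|)^*(X)\le\sup_Y\big(f^*(Y)-H(|X-Y|)\big).\tag{8}$$

**Lemma 6.** *Along every subsequence, the Green function $w=G\delta_Y$ has profile $-b|X-Y|^2/4$ on $0<|X-Y|<2\kappa/b$.*

*Proof.* Take $Y=0$. The upper bound follows from Proposition 2 and interior estimates.

Form $U$ from $w$ as in Lemma 3, with $f=-1$. The logarithmic pole of $w$ gives $|X||U|\to\hbar^{-3/2}/2\pi$ as $X\to0$. So $\hbar\log(|X||U|)+C_0|X|^2/4$ is subharmonic across $0$, up to $O(\sqrt\hbar)$. The maximum principle gives
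$$\limsup_{X\to0}w^*(X)=0 .$$
By the strong maximum principle, it now suffices to show that $w^*+b|X|^2/4$ is subharmonic on the punctured disc.

Let $\varphi$ be smooth, with $\Delta\varphi<-b$ and $\nabla\varphi\ne0$ at a point $X_0\neq0$. Let $D_\varphi$, $D^+_\varphi$ and $\mathcal P_\varphi$ denote $e^{-\varphi/\hbar}(\cdot)e^{\varphi/\hbar}$ applied to $D$, $D^*$ and $\mathcal P$. For $f$ supported near $X_0$, commutator identities give
$$\|D_\varphi f\|^2\ge2\hbar\int(-\Delta\varphi-B)|f|^2,\qquad\|D^+_\varphi f\|^2\ge2\hbar\int(B-\Delta\varphi)|f|^2,$$
$$\|D_\varphi f\|^2+\|D^+_\varphi f\|^2=2\|(\Pi-i\nabla\varphi)f\|^2\ge c\|f\|^2 .$$
Using both factorizations in (2), we obtain $\|\mathcal P_\varphi f\|\ge c\sqrt\hbar\|f\|$. Apply this to a cutoff of $e^{-\varphi/\hbar}w$, after adding $|X-X_0|^4$ to $\varphi$. It shows that $w^*-\varphi$ has no finite local maximum at $X_0$.

Suppose subharmonicity fails. Then there is a quadratic $\varphi$, with invertible Hessian and $\Delta\varphi<-b$, such that $w^*-\varphi$ has a strict local maximum at some $X_0$. For small $y$, the function $w^*-\varphi(\cdot-y)$ has a maximum nearby. By the previous paragraph it lies at the unique critical point of $\varphi(\cdot-y)$, which must be $X_0+y$.

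Therefore $w^*(X')\le w^*(X)+C|X'-X|^2$ for all $X,X'$ near $X_0$, and $w^*$ is locally constant. Then $\varphi$ has a local minimum, contradicting $\Delta\varphi<0$. ∎

## 5. The lower bound

### 5.1 Reduction to a local statement

By tightness, the event that $B_0+\eta W$ is a double well is, up to a null set, a countable union of events $\{B\in\mathcal K\}$. Fix such a $\mathcal K$ and a small $\varepsilon>0$. Let $\kappa_1$ be a large constant depending on $\mathcal K$, chosen in Section 5.3.

Cut $\mathcal K$ into finitely many compact pieces. On each piece, still denoted $\mathcal K$, we can find one bounded continuous mirror-symmetric function $\kappa'(x)$ such that, for every $B\in\mathcal K$:

- $\kappa'\ge\kappa(B)+\varepsilon$ everywhere;
- $\kappa'=\kappa_1$ at the wells of $B$;
- the distance $\Phi$ to the axis $\{x_1=0\}$ in the metric $\kappa'|dx|$ satisfies $2\Phi(z_\pm)\le S(B)+C\varepsilon$.

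Let $\rho=|\psi_1|^2+|\psi_2|^2$, and let $x^*$ maximize $\rho e^{-2\Lambda\Phi}$. Since $\rho$ concentrates at the wells and $\Phi\ge0$,
$$\rho(x^*)\ge e^{-(S(B)+C_1\varepsilon)\Lambda}.\tag{9}$$
By Theorem A, $x^*$ lies in a fixed ball.

For $x\in\Lambda^{-1}\mathbb Z^2$, let $\mathcal B_x$ be the set of $B\in\mathcal K$ that have a maximizer within $1/\Lambda$ of $x$ and satisfy
$$\lambda_2-\lambda_1\le e^{-(S(B)+(C_1+1)\varepsilon)\Lambda}.\tag{10}$$
Only $O(\Lambda^2)$ of these sets are nonempty.

An *atom at $x$* is $0$, or the real or imaginary part of
$$\mathbf e\,\exp\big((-\nu+i\xi\cdot X-M|X-q|^2)/\hbar\big),$$
where $X$ is centered at $x$ and $\mathbf e$ is a coordinate vector. The parameters $\nu$, $M>0$ and the coordinates of $\xi$ and $q$ lie in $\hbar\mathbb Z\cap[-1/\hbar,1/\hbar]$. There are $O(\hbar^{-12})$ atoms. Below we tacitly round parameters to this grid, as Lemma 5 allows.

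An atom $a$ is always added to $\mathcal A$ together with its mirror image. The field then changes by $W_a$, the sum of $\operatorname{curl}_Xa$ and its reflection. This corresponds to shifting $Z$ by $\zeta=\eta^{-1}e^{|\cdot|^2}\operatorname{curl}_Xa$. Call $a$ *admissible* if the Cameron–Martin norm of this shift satisfies
$$\int|\hat\zeta|^2\langle\xi'\rangle^2e^{2\omega(|\xi'|)}d\xi'\le1 .$$

Suppose the parameters stay bounded and $M$ stays away from $0$. Then
$$|\hat\zeta(\Lambda\xi')|\le\ell^2\hbar^{-C}\langle\xi'\rangle\sum_\pm e^{-(\nu+|\xi'\pm\xi|^2/4M)/\hbar}.$$
Since $\ell\Lambda=1/\hbar$, the atom is admissible for small $h$ as soon as, with a fixed margin,
$$\nu>1\ \text{ in case (H)},\qquad \nu>|\xi|^\sigma+CM^{\sigma/(2-\sigma)}\ \text{ in case (G)}.\tag{11}$$
Such an atom has physical size $\ell e^{-\nu/\hbar}=o(h^{3/2})$, so it moves the low eigenvalues by $o(h^2)$.

**Proposition 7.** *There is an integer $n$ with the following property. Let $\beta<k$ in case (H), and let $\beta$ be arbitrary in case (G). For small $h$, every $x$ and every $B\in\mathcal B_x$, there are admissible atoms $a_1,\dots,a_n$ at $x$ such that*
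$$\Big|\Big\{t\in[-1,1]^n:\ B^t:=B+\sum t_jW_{a_j}\in\mathcal B_x\Big\}\Big|\le\Lambda^{-\beta}.\tag{12}$$

**Proof of Theorem B.** Fix a tuple of admissible atoms, and let $\mathcal B'$ be the set of $B\in\mathcal B_x$ for which this tuple satisfies (12).

For any field $B$, the set of $t\in[-\frac12,\frac12]^n$ with $B^t\in\mathcal B'$ has measure at most $\Lambda^{-\beta}$. Indeed, if it is nonempty, apply (12) at one of its points. By Fubini's theorem, $\mathbb P(B^t\in\mathcal B')\le\Lambda^{-\beta}$ for some such $t$. The Cameron–Martin formula and Hölder's inequality then give $\mathbb P(\mathcal B')\le C_\theta\Lambda^{-\theta\beta}$ for every $\theta<1$.

Summing over tuples and over $x$,
$$\mathbb P\big(B\in\mathcal K\text{ and (10) holds}\big)\le C\Lambda^{2-\theta\beta}\hbar^{-12n}\le Ch^c$$
for suitable $\theta$ and $\beta$. In case (H) this uses $k>2$.

Integrate against $dh/h$. Almost surely on $\{B\in\mathcal K\}$, the set of $h$ satisfying (10) has finite logarithmic measure. A diagonal argument with $\varepsilon\to0$, together with Theorem A, completes the proof. ∎

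**Setup for Proposition 7.** It suffices to take arbitrary sequences $h\to0$, $x_h\to x_\infty$ and $B_h\to B_\infty$ with $B_h\in\mathcal B_{x_h}$, and to prove (12) along a subsequence with a uniformly bounded number of atoms.

In a symmetric gauge, the antiunitary involution $\Theta\psi=\overline{\psi\circ\iota}$ commutes with $L$. Choose $\psi_i=\Theta\psi_i$ for $i=1,2$, and let $P$ be the projector onto their span. A superscript $t$ denotes the corresponding objects for $B^t$.

Put $m=\rho(x^*)^{1/2}$ and $u_i=\psi_i/m$, as functions of $X$. By maximality,
$$|u_i|\le Ce^{C|X|/\hbar}\quad\text{on }\mathbb R^2 .\tag{13}$$
One of the two functions, which we call $u$, has $u^*(0)=0$. There are three cases.

### 5.2 The maximum is within $O(\ell)$ of the axis

By (9) and (10), $(\lambda_2-\lambda_1)/m^2$ is negligible. Put $\psi_\pm=(\psi_1\pm i\psi_2)/\sqrt2$ and $u_\pm=\psi_\pm/m$. Then $\mathcal Pu_\pm$ is locally negligible. Also $\Theta\psi_+=\psi_-$ and $|\psi_+|^2+|\psi_-|^2=\rho$, so neither profile $u_\pm^*$ is identically $-\infty$.

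By Lemmas 3 and 4, both profiles are touched from above by paraboloids at a common point. By (13), we can increase the openings so that the paraboloids lie strictly above everywhere else. Lemma 5 then gives an atom $a$ with bounded parameters and $|\langle u_-,V_au_+\rangle|\ge e^{-C/\hbar}$.

The mirror atom contributes the same matrix element, because
$$\langle\psi_-,\Theta V_a\Theta\psi_+\rangle=\langle V_a\psi_-,\psi_+\rangle=\langle\psi_-,V_a\psi_+\rangle .$$
So when $ta$ and its mirror image are added, the off-diagonal entry of $PL^tP$ in the basis $\psi_\pm$ has a linear term of modulus at least $|t|m^2e^{-C/\hbar}$.

By (13), the quadratic terms are $O(t^2m^2e^{C/\hbar})$, and $\|(1-P)L^tP\|\le|t|me^{C/\hbar}$. By Lemma 1 and the Schur complement formula, for $\nu$ large and $|t|\le e^{-\nu/\hbar}$,
$$\lambda_2^t-\lambda_1^t\ge|t|m^2e^{-C/\hbar}-C(\lambda_2-\lambda_1).$$
The atom $e^{-\nu/\hbar}a$ is admissible for large $\nu$. For this atom, (10) can hold only on a set of parameters of negligible measure. This proves (12).

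### 5.3 The maximum tends to a well

In the two remaining cases, $\operatorname{dist}(x_h,\text{axis})/\ell\to\infty$. Write $\kappa'=\kappa'(x_\infty)$.

A subsequence of $(\Phi(x_h+\ell X)-\Phi(x_h))/\ell$ converges locally uniformly to a $\kappa'$-Lipschitz function $\phi$. Since $\Phi$ is a distance, $\min_{|X|=T}\phi=-\kappa'T$ for every $T$. Letting $T\to\infty$ gives a unit vector $e$ with $\phi\le-\kappa'e\cdot X$. Hence
$$u_i^*\le-\kappa'e\cdot X,\qquad u^*(0)=0 .\tag{14}$$
For the same reason, $B^t\in\mathcal B_{x_h}$ implies, for bounded $X$,
$$\rho^t(X)^{1/2}\le e^{(-\kappa'e\cdot X+o(1))/\hbar}\max_{|X'|\le\hbar}\rho^t(X')^{1/2}.\tag{15}$$

Suppose first that $x_\infty$ is a well of $B_\infty$, so that $\kappa'=\kappa_1$. Let $r\le1/100$ be a small absolute constant. In this subsection, $C$ is independent of $\kappa_1$.

*The atom.* Put $M=8\kappa_1/r^2$. Apply Lemma 5 with $w=u$ and $\varphi_1=\varphi_2=-\kappa_1e\cdot X+\frac M2|X|^2$. Taking a real or imaginary part gives an atom $a$ with
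$$|\xi|\le3\kappa_1,\qquad a^*\le2\kappa_1e\cdot X-M|X|^2,\qquad|\langle u,V_au\rangle|\ge e^{-o(1)/\hbar}.$$

Add $ta$ and its mirror image, and put $F_i(t)=P^t\psi_i/m$. By Lemma 1 and the Riesz formula, $F_i$ is holomorphic for $|t|\le e^{-(r\kappa_1+C)/\hbar}$, and there
$$\|F_i(t)-u_i\|_\infty\le|t|\,e^{(r\kappa_1+C)/\hbar}.\tag{16}$$
Let $F$ be the $F_i$ with $F(0)=u$, and put $\dot u=F'(0)$. Differentiating $(L^t-\lambda_i)P^t\psi_i=P^t(L^t-L)\psi_i$ shows that on bounded sets, up to negligible terms,
$$\mathcal P\dot u=V_au+O\big(\ell^2m^2e^{o(1)/\hbar}(|u_1|+|u_2|)\big).\tag{17}$$

*The error in (17).* By Lemma 3, the nonpositive function $u^*+\kappa_1e\cdot X$ has mean at least $-25C_0$ on $|X|=10$. So $\sup u^*\ge9\kappa_1-C$. Since $\|u\|_{L^2(dX)}=1/(\ell m)$, this forces $\ell m\le e^{-8\kappa_1/\hbar}$ when $\kappa_1$ is large. The error in (17) therefore has profile at most $-10\kappa_1$ on $|X|\le4$.

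*The scattered wave.* Pair (17) with $\chi u$, where $\chi$ drops from $1$ to $0$ in a thin annulus around $|X|=r$. This gives
$$|\langle[\mathcal P,\chi]u,\dot u\rangle|\ge e^{-o(1)/\hbar}.$$
Hence $\dot u^*\ge-r\kappa_1$ at some point of that circle.

On $r/2<|X|<4$ we have $(\mathcal P\dot u)^*\le-\kappa_1$. So $v=\max(\dot u^*,-\kappa_1)$ satisfies $\Delta v\ge-C_0$ there. By (16), $v\le r\kappa_1+C$. In this annulus, the disc $|X-e|\le1/10$ has harmonic measure at least $c/\log(1/r)$ from every point of $|X|=r$. If $v\le-\kappa_1/10$ on that disc, then
$$-r\kappa_1\le r\kappa_1+C-\frac{c\,\kappa_1}{10\log(1/r)} .$$
This is false if $r$ is chosen small and then $\kappa_1$ large. So there are points $Y_h$ with $e\cdot Y_h\ge\frac9{10}-o(1)$ and $|\dot u(Y_h)|\ge e^{-\kappa_1/(9\hbar)}$.

*Conclusion.* Put $t_0=e^{-\kappa_1/(5\hbar)}$. Since $\sigma<1$, (11) shows that $t_0a$ is admissible for large $\kappa_1$. By (16) and Cauchy's inequality, $F'(t)(Y_h)=(1+o(1))\dot u(Y_h)$ for $|t|\le t_0$.

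For real $|t|\le t_0$, the $P^t\psi_i$ are almost orthonormal. So (15) and (16) imply
$$|F(t)(Y_h)|\le e^{(-9\kappa_1/10+o(1))/\hbar}.$$
This can hold on at most a fraction $e^{-\kappa_1/(2\hbar)}$ of $[-t_0,t_0]$, which proves (12).

### 5.4 The maximum is in the barrier

Finally suppose $x_\infty$ is not a well. This case produces the constant in (1). We use $G$, $H$ and $\kappa$ from Section 4, together with (14) and (15). We cut off the $u_i$ outside the disc where the model agrees with $L$.

**A chain of scatterers.** The minimizer $t_*$ in (1) satisfies $t_*\le2\kappa$. Choose $d$ with $bd$ slightly below $t_*$, so that
$$p:=bd/2<\kappa,\qquad(bd)^\sigma+bd^2/4\le(\kappa+\varepsilon/2)d .\tag{18}$$
Put $\mu=\kappa'-p$ and $X_j=jd\,e$ for $0\le j\le R$. Set $M_0=M$, $M_j=M/j$ for $j\ge1$, and
$$\alpha_0=\mu\,e\cdot X-M|X|^2,\qquad\alpha_j=-M_j|X-X_j|^2\quad(j\ge1).$$
Take $M$ large enough, independently of $R$, that $M>\mu/(2d)$ and $\alpha_j-\kappa'e\cdot X\le1$ for all $j$. We will use the inequality
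$$H(|Y|)\ge p\,e\cdot Y-p^2/b,\quad\text{with equality only at }Y=de.\tag{19}$$

We construct $a_j=\mathbf e_je^{(i\xi_j\cdot X+\alpha_j)/\hbar}$ for $j<R$, and functions $u^{(0)}=u$, $u^{(j+1)}=GV_{a_j}u^{(j)}$, such that for $j\ge1$
$$u^{(j)*}\le-p\,e\cdot X+jp^2/b,\qquad u^{(j)*}(X_j)=-jbd^2/4>(\mathcal Pu^{(j)})^*(X_j).\tag{20}$$

The first inequality follows by induction from (8), (14) and (19), whatever the frequencies. The strict inequality follows from $\mathcal Pu^{(j)}=V_{a_{j-1}}u^{(j-1)}$, with a margin of at least $p^2/b$.

For the equality, write $u^{(j+1)}(X_{j+1})=\langle w,V_{a_j}u^{(j)}\rangle$ with $w=G\delta_{X_{j+1}}$. By Lemma 6 and (19),
$$w^*\le-p\,e\cdot(X_{j+1}-X)+p^2/b,$$
with equality at $X_j$. Add $\frac12M_j|X-X_j|^2$ to this majorant and to the majorant of $u^{(j)*}$, which is given by (14) when $j=0$. The two resulting polynomials sum to $-\alpha_j-(j+1)bd^2/4$.

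Lemma 5 now provides $\mathbf e_j$ and $\xi_j$ for which a neighborhood of $X_j$ contributes $e^{-((j+1)bd^2/4+o(1))/\hbar}$. By (8), the rest is exponentially smaller. This proves (20), with
$$|\xi_0|\le\kappa'+p+o(1),\qquad|\xi_j|\le bd+o(1)\quad(j\ge1).$$

**The perturbed eigenfunctions.** We add the real potential
$$a^t=\sum_{j<R}e^{-\nu_j/\hbar}\operatorname{Re}(\zeta_ja_j),\qquad\zeta_j=t_{2j+1}+it_{2j+2},\qquad t\in[-1,1]^{2R}.$$
The $\nu_j$ will be chosen so that (11) holds. Let $\mathcal V=V_{a^t}-(a^t)^2$. On the form domain, $G\mathcal V$ has norm $O(e^{-c/\hbar})$. Hence
$$u(t)=\sum_{n\ge0}(G\mathcal V)^nu\tag{21}$$
converges, and it solves the perturbed equation wherever the model agrees with $L$. Define $u_1(t)$ and $u_2(t)$ in the same way, each with its own $E$. By the choice of $M$, both are at most $e^{(1+o(1))/\hbar}$ on $|X|\le\hbar$.

Cut off $m(u_i(t)-u_i)$ at a radius $|X|$ tending slowly to infinity. Add the result and its $\Theta$-image to $\psi_i$. By (13) and the decay of $Gf$, this produces quasimodes for $L^t-\lambda_i$ whose errors are negligible relative to $m$. They are almost orthonormal, since $m\le e^{-c\Lambda}$ by Theorem A.

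By Lemma 1 and interior estimates, the quasimodes differ from their projections under $P^t$ by an amount negligible relative to $m$. Thus on bounded sets $\rho^t/m^2$ is comparable to $|u_1(t)|^2+|u_2(t)|^2$, up to negligible terms. By (15),
$$B^t\in\mathcal B_{x_h}\quad\Longrightarrow\quad|u(t)(X_R)|\le e^{(2-\kappa'Rd)/\hbar}.\tag{22}$$

**One coefficient is large.** Expand (21) in $\zeta$ and $\bar\zeta$. Consider a term that uses the scatterers in the order $j_1,\dots,j_n$, and omit its factors $e^{-\nu_j/\hbar}$. By (8), its profile at $X_R$ is at most
$$\sup_{Y_1,\dots,Y_n}\Big[-\kappa'e\cdot Y_1+\sum_{i=1}^n\big(\alpha_{j_i}(Y_i)-H(|Y_{i+1}-Y_i|)\big)\Big],\qquad Y_{n+1}=X_R.\tag{23}$$
Terms coming from $(a^t)^2$ obey the same bound, with some consecutive points $Y_i$ constrained to be equal.

For the coefficient of $\zeta_0\cdots\zeta_{R-1}$, the order is a permutation. Let $Y^{(j)}$ be the point attached to scatterer $j$. By (19), the bracket in (23) is at most
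$$-Rbd^2/4+\mu\,e\cdot(Y^{(0)}-Y_1)-\sum_jM_j|Y^{(j)}-X_j|^2 .$$

- If $j_1=j\ge1$, the last two terms total at most $-\mu jd+\mu^2(j+1)/(4M)$, which is negative.
- If $j_1=0$, the value $-Rbd^2/4$ is attained only when every $Y^{(j)}=X_j$ and every step equals $de$.

So $u^{(R)}(X_R)$ exponentially dominates all other contributions. The coefficient of $\zeta_0\cdots\zeta_{R-1}$ in $u(t)(X_R)$ therefore has modulus
$$e^{-(\Sigma+o(1))/\hbar},\qquad\Sigma=Rbd^2/4+\sum_j\nu_j .\tag{24}$$

**Conclusion in case (G).** By (11), we may take $\nu_0$ independent of $R$ and
$$\nu_j=(bd)^\sigma+\varepsilon d/8+C(M/j)^{\sigma/(2-\sigma)}\qquad(j\ge1).$$
By (18) and $\kappa'\ge\kappa+\varepsilon$, we have $\Sigma\le\kappa'Rd-3$ for large $R$.

Truncate (21) at a fixed order, so that the remainder at $X_R$ is $O(e^{-(\Sigma+1)/\hbar})$. This leaves a polynomial in $t$ of bounded degree. By (22) and (24), on the set in (12) it is at most $e^{-(1-o(1))/\hbar}$ times its largest coefficient. The Remez inequality bounds the measure of that set by $e^{-c/\hbar}$, which is $O(\Lambda^{-\infty})$.

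**Conclusion in case (H).** Here we need the precise exponent. Since $\kappa^2=b$,
$$1+H(y)\ge\max(1,\kappa y),\qquad 1+bd^2/4=\kappa d+(1-\kappa d/2)^2 .$$
Fix $R$ with $2\varepsilon R/\kappa\ge5$, and let $\delta>0$ be small. Take $\nu_j=1+\delta/(2R)$ and $d$ close to $t_*/b=2/\kappa$. Then
$$\Sigma\le\kappa Rd+\delta\le\kappa'Rd-3 .$$
Now take $M$ large. Then (11) holds, and $\alpha_j-\nu_j\le-1-\frac M{2R}|X-X_j|^2$.

Consider a term in which a scatterer repeats, say $j_i=j_{i'}$ with $i<i'$. In (23), with the amplitudes restored, use $1+H\ge1$ for the steps from $i$ to $i'$, and $1+H(y)\ge\kappa y$ for the others. The profile is at most
$$\sup_Y\Big[-1-\kappa Rd-(\kappa'-\kappa)\,e\cdot Y_1+\kappa|Y_i-Y_{i'}|-\frac M{2R}\sum_l|Y_l-X_{j_l}|^2\Big]\le-1-\kappa Rd+\frac{CR}M .$$
For large $M$, this is less than $-\Sigma-1+2\delta$. The tail of (21) is controlled as in case (G).

The remaining terms form a polynomial that is affine in each $t_j$. On the set in (12), it is at most $e^{-(1-3\delta)/\hbar}$ times its largest coefficient.

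For every $\theta<1$ and all complex $c_0,c_1$,
$$\int_{-1}^1|c_0+c_1t|^{-\theta}dt\le C_\theta\max(|c_0|,|c_1|)^{-\theta}.$$
Apply this in each variable and use Chebyshev's inequality. The set in (12) has measure at most
$$Ce^{-\theta(1-3\delta)/\hbar}\le C\Lambda^{-\theta(1-3\delta)k}.$$
This is less than $\Lambda^{-\beta}$ for $\theta$ near $1$ and $\delta$ small.

In both cases, $R$ is bounded in terms of $\mathcal K$ and $\varepsilon$ alone. This proves Proposition 7, and hence Theorem B. ∎

## 6. Proof of Corollary C

Part (i) is Theorem A in case (H), with $k$ arbitrarily large.

For (ii), let $\mathcal U_n$ be the set of $V$ for which the strict inequality holds at some $h<1/n$, with $\lambda_1$ and $\lambda_2$ below the essential spectrum. This set is open, because a Schwartz perturbation has a bounded vector potential that depends continuously on it.

To prove density, fix $V$ and finitely many Schwartz seminorms. Take $k>2$ larger than their orders. For small $\eta$, with probability close to $1$, the field $\eta W$ is small in these seminorms and $B_0+V+\eta W$ is a double well. Since $N(h)\to\infty$, Theorem B gives the strict inequality at some $h<1/n$. It persists when $W$ is mollified slightly, which makes it a Schwartz function. So each $\mathcal U_n$ is open and dense, and $\bigcap_n\mathcal U_n$ is residual. ∎
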